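\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\mb}{\overline{\mu}}
\newcommand{\hb}{{\bar h}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Inf}{Inf}
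\DeclareMathOperator{\avg}{avg}

\begin{document}

\title{Effective Convergence of Bisection Ratios of Sparse Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $p$-hybrid bisection of a graph interpolates between its maximum bisection ($p=1$) and its minimum bisection ($p=0$). For random graphs with prescribed degrees and every $p\in[0,1]$, we prove that the $p$-hybrid bisection ratio converges, with an explicit two-sided error bound. The bound decays very slowly, but it shows that the limit is computable. In particular, the minimum bisection constant of random regular graphs is computable. We also express the limit as a variational problem over finite block models.
\end{abstract}

\maketitle

\section{Introduction}

The interpolation method of Guerra and Toninelli \cite{GuTo} was used by Bayati, Gamarnik, and Tetali \cite{BGT} to show that the maximum cut and related parameters of a sparse random graph converge when divided by $n$. Salez \cite{Sal} extended this to prescribed degrees. Huang \cite{Hua} treated the maximum bisection and, more generally, the $p$-hybrid bisection for $p\ge\frac12$. Aronow and Lopatto \cite{ArLo} used Huang's interpolation to show that maximum cut and maximum bisection have the same limit on random regular graphs.

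The method has two limitations. First, it needs a concavity property that fails for $p<\frac12$. For this reason the convergence of the minimum bisection was left open in \cite{Hua}, although its large-degree asymptotics were known \cite{DMS}. Second, superadditivity compares a finite system with its limit in one direction only. Even for $p=1$, it does not say how large $n$ must be for the ratio to be near its limit.

More is known for some related models. The M\'ezard--Parisi formula has been proved for diluted spin glasses with Poisson degrees that satisfy the interpolation bound \cite{OAI,Pan}. For Gaussian spin glasses without convexity, Ho \cite{Ho} proved convergence, with a polynomial rate for finitely many spin values, and Chen, Ho, and Issa \cite{CHI} identified the limit. The last two proofs use log-concavity of the conditional law of the Gaussian disorder.

In this paper we remove both limitations. For every $p\in[0,1]$ and every degree sequence, we bound the distance between the expected hybrid bisection ratio and its limit. It follows that the limit can be computed to any given accuracy. We also give a formula for it.

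The main idea is to compare two graph sizes through a block model with boundedly many types. From the nearly optimal bisections at one size, an entropy increment argument extracts a block model that can be planted almost undetectably. We then plant this model at the other size. Detectability is measured by the largest Bethe free energy of a belief propagation fixed point, which does not depend on $n$.

Several ingredients come from earlier work. The annealed entropy $\Sigma$ and its monotonicity under splittings are due to Bowen \cite{Bow}; see also \cite{BBS,BaSz,BoCa}. Undetectable planting is studied in \cite{KrZd}. Section~\ref{sec-plant} adapts the pinning and cavity arguments of \cite{CKPZ,Mon}; compare also \cite{DoMo}. Lemma~\ref{lem-mono} is a version of the monotonicity of potential functionals in coding theory \cite{KYMP}. The first step of Section~\ref{sec-rare} establishes endogeny in the sense of \cite{AlBa}. The increment argument is modeled on the proof of Szemer\'edi's regularity lemma.

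\section{Preliminaries}

\subsection{Random Graphs with Given Degree Sequence}

Let $d:[n]\to\NN$ have even sum $N$. Vertex $v$ has half-edges, or \emph{ports}, numbered $1,\dots,d(v)$. A uniform perfect matching of the half-edges induces the random multigraph $\GG_d$. We write $\hb$ for the partner of a half-edge $h$.

Let $\mu_d$ be the empirical law of $d$. For laws on $\NN$ with finite mean, write $\mb$ for the mean of $\mu$, and let
\[
\cW(\mu,\mu')=\sum_{i\ge1}\Big|\sum_{k\ge i}(\mu(k)-\mu'(k))\Big|.
\]
We say that $d_n$ \emph{converges in distribution} to $\mu$ if $\cW(\mu_{d_n},\mu)\to0$. This is equivalent to convergence of all degree frequencies and of the mean. Call $\mu$ \emph{rational} if it has finite support and rational weights.

\subsection{Hybrid Bisections}

Put $p_{+1}=p$ and $p_{-1}=1-p$. A \emph{configuration} $G$ is a perfect matching with a sign $J_e\in\{\pm1\}$ on each edge. Under the law $Q$, the matching is uniform and the signs are independent with law $(p_J)$. A \emph{bisection} is a vector $\sigma\in\{\pm1\}^n$ with $|\sum_v\sigma_v|\le1$. Set
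\[
\cut_G(\sigma)=\sum_{e=uv}J_e\one\{\sigma_u\ne\sigma_v\},\qquad MB(G)=\max_{\text{bisections }\sigma}\cut_G(\sigma).
\]
The \emph{$p$-hybrid bisection} $HB_p$ of a graph is the average of $MB$ over the signs. Thus $HB_1$ is the maximum bisection and $-HB_0$ is the minimum bisection. We study
\[
\psi_p(d)=\tfrac1n\EE\,HB_p(\GG_d)=\tfrac1n\EE_Q MB .
\]

Adding an edge changes $HB_p$ by at most $1$. Salez's estimate for such parameters (\cite{Sal}; see \cite[Proposition 6.1]{Hua}) says that, for $d,d':[n]\to\NN$,
\begin{equation}\label{eq-lip}
|\psi_p(d)-\psi_p(d')|\le2\cW(\mu_d,\mu_{d'}).
\end{equation}
Exposing the $N/2$ signed edges one at a time gives a martingale for $MB$ with increments at most $4$. Hence
\begin{equation}\label{eq-azuma}
\EE_Q\,e^{\lambda(MB-n\psi_p(d))}\le e^{4N\lambda^2}\qquad(\lambda\in\mathbb R).
\end{equation}
By the Gibbs variational inequality, every random configuration $G$ therefore satisfies
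\begin{equation}\label{eq-transport}
\EE\,MB(G)\le n\psi_p(d)+4\sqrt{N\KL(G\|Q)},
\end{equation}
where $\KL(G\|Q)$ is the relative entropy of its law. We write $H$ for entropy and $I$ for mutual information. All logarithms are natural.

\section{Results}

\subsection{Rate of Convergence}

Let $\log^*n$ be the number of times the logarithm must be applied to $n$ to reach a value at most $1$. Our main result is the following.

\begin{thm}\label{thm-rate}
There are an absolute constant $C$ and, for each $p\in[0,1]$, a function $\Psi_p$ on laws with finite mean, $2$-Lipschitz for $\cW$, with the following property. For all $n\ge2$ and $d:[n]\to\NN$ with even sum,
\begin{equation}\label{eq-rate}
|\psi_p(d)-\Psi_p(\mu_d)|\le\frac{C(1+\mb_d)}{(\log^*n)^{1/8}}+4\sum_{k>\log^*n}k\mu_d(k).
\end{equation}
If $d_n$ converges in distribution to $\mu$, then $\frac1nHB_p(\GG_{d_n})\to\Psi_p(\mu)$ almost surely and in expectation.
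\end{thm}

For $p\ge\frac12$, the last sentence is the main theorem of \cite{Hua}.

\begin{cor}\label{cor-comp}
There is an algorithm which, given rational $p$, $\mu$ and $\delta>0$, computes $\Psi_p(\mu)$ to within $\delta$. In particular, the limiting minimum bisection ratio of random $r$-regular graphs is computable, uniformly in $r$.
\end{cor}

\subsection{The Limit}

A \emph{type set} is a finite set $A$ with an involution $a\mapsto\bar a$ and signs $J(a)=J(\bar a)$ such that $p_{J(a)}>0$. Let $\mu$ be rational with $\mb>0$. A \emph{block model} $P$ is the law of a spin $\sigma\in\{\pm1\}$, a degree $k\sim\mu$, and a \emph{star} $x=(x_1,\dots,x_k)\in A^k$. We require that $\EE\sigma=0$, and that
\[
\rho(a)=\EE\,\#\{i:x_i=a\}/\mb
\]
satisfy $\rho(a)=\rho(\bar a)>0$. The model describes graphs in which half-edges of type $a$ are matched at random to half-edges of type $\bar a$, by edges of sign $J(a)$. With $\bar\sigma(a)=\EE[\sigma\,\#\{i:x_i=a\}]/(\mb\rho(a))$, its cut per vertex is
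\[
\cut(P)=\frac{\mb}4\sum_a\rho(a)J(a)\big(1-\bar\sigma(a)\bar\sigma(\bar a)\big).
\]

Let $\cP_\rho$ be the set of laws of random probability vectors on $A$ with mean $\rho$. Given $\pi\in\cP_\rho$, take $\eta,\eta'\sim\pi$ and $J\sim(p_J)$ independently, and put
\[
\ell(a)=\frac{\eta(\bar a)\one\{J(a)=J\}}{\rho(a)p_J}.
\]
Let $\ell_1,\ell_2,\dots$ be independent copies of $\ell$, and set
\[
Z_{\rm v}=\sum_xP(x|k)\prod_{i=1}^k\ell_i(x_i),\qquad Z_{\rm e}=\sum_a\eta'(a)\ell(a).
\]
The \emph{Bethe functional} is
\[
\cB(\pi)=\EE[Z_{\rm v}\log Z_{\rm v}]-\frac{\mb}2\EE[Z_{\rm e}\log Z_{\rm e}],\qquad k\sim\mu .
\]
Next choose a pair $(k,i)$ with $1\le i\le k$, each with probability $\mu(k)/\mb$, and let $w(a)=\sum_{x:x_i=a}P(x|k)\prod_{j\ne i}\ell_j(x_j)$. The \emph{belief propagation operator} $\cT:\cP_\rho\to\cP_\rho$ is defined by
\[
\int f\,d(\cT\pi)=\EE\big[|w|_1\,f(w/|w|_1)\big].
\]
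Both $\cB$ and $\cT$ are weakly continuous, and $\cP_\rho$ is compact and convex. So we may define
\[
\cB^*(P)=\max\{\cB(\pi):\cT\pi=\pi\}.
\]
We will see that $\cB^*(P)\ge0$.

\begin{thm}\label{thm-formula}
For every $p\in[0,1]$ and every rational $\mu$ with $\mb>0$,
\[
\Psi_p(\mu)=\sup_P\Big\{\cut(P)-4\sqrt{\mb\,\cB^*(P)}\Big\}=\lim_{b\downarrow0}\ \sup\{\cut(P):\cB^*(P)\le b\},
\]
where $P$ ranges over block models on all type sets.
\end{thm}

By continuity, this determines $\Psi_p$ on all laws with finite mean.

\begin{rem}
For bounded degrees we expect a polynomial rate in \eqref{eq-rate}, and we have not been able to prove one. The function $\log^*$ comes from the iteration in Section~\ref{sec-extract}. The algorithm of Corollary~\ref{cor-comp} is correspondingly impractical.
\end{rem}

\section{Labelings}

\subsection{Conventions}

In Sections 4--8, $\mu$ is rational and supported on $\{0,\dots,\Delta\}$, $\mb>0$, and $\mu_d=\mu$. The number $\Lambda\ge8$ is an upper bound for $\Delta$, for $1/\mb$, and for $1/p_J$ whenever $p_J>0$. It also bounds $|A|$ and $1/\gamma$ when a type set $A$ and an accuracy $\gamma\in(0,1]$ are given.

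Let $\exp^{(j)}$ be the $j$-fold exponential. A quantity is \emph{tame} if it is at most $\exp^{(C)}(\Lambda)$ for an absolute constant $C$. A quantity is $o(1)$ if, for every $\beta\in(0,1)$, its absolute value is at most $\beta$ once $n\ge\exp^{(C)}(\Lambda/\beta)$. For random quantities this refers to the expected absolute value. Parameters chosen \emph{large} are tame, and parameters chosen \emph{small} have tame reciprocal. We often use that entropy on a set of tame size is H\"older continuous with a tame constant.

\subsection{Annealed Entropy}

A \emph{labeling} $y$ gives each vertex a label $y_v$ from a finite set, and each half-edge a type $y_h$ from a type set. The label of a vertex must determine its degree and the types at its ports. Unless we say otherwise, it consists of just these data. The labeling is \emph{compatible} with $G$ if every edge $\{h,\hb\}$ has $y_\hb=\overline{y_h}$ and sign $J(y_h)$. For a uniform vertex $v$, and with $\rho$ the empirical law of the types, define
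\[
\Sigma(y)=H(y_v\,|\,d(v))-\frac{\mb}2D(\rho),\qquad D(\rho)=H(\rho)-\sum_a\rho(a)\log p_{J(a)}.
\]

\begin{lem}\label{lem-first}
For label and type sets of tame size, $\sum Q(G)e^{-n\Sigma(y)}\le e^{o(n)}$, where the sum is over all compatible pairs $(G,y)$.
\end{lem}

\begin{proof}
Divide a set $F$ of half-edges into a tame number of classes, and write $c_h$ for the class of $h$. By Stirling's formula, the number of matchings of $F$ giving $(c_h,c_\hb)$ a prescribed attainable empirical law is
\begin{equation}\label{eq-count}
(|F|-1)!!\,\exp\Big(-\frac{|F|}2I(c_h;c_\hb)+o(n)\Big).
\end{equation}
So a fixed labeling is compatible with probability at most $e^{-ND(\rho)/2+o(n)}$. There are $e^{o(n)}$ empirical laws of labels, and each is attained by at most $e^{nH(y_v|d(v))}$ labelings.
\end{proof}

Let $\phi_h$ be a function of the port number of $h$ and the label of its vertex. To \emph{split} a compatible labeling by $\phi$, replace each type $y_h$ by $(y_h,\phi_h,\phi_\hb)$ and append the new types to the vertex labels. The new involution is $(a,\phi,\phi')\mapsto(\bar a,\phi',\phi)$.

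\begin{lem}\label{lem-split}
Splitting decreases $\Sigma$ by at least $\frac{\mb}2I(\phi_h;\phi_\hb\,|\,y_h)$, where $h$ is a uniform half-edge.
\end{lem}

\begin{proof}
Let $b=H(\phi_\hb\,|\,y_h,\phi_h)$. The entropy of the vertex label grows by at most $\mb b$. By symmetry, the entropy of the type grows by $2b+I(\phi_h;\phi_\hb|y_h)$.
\end{proof}

\subsection{Markov Trees}

Fix a block model $P$. To sample a \emph{branch}, choose $(k,i)$ with probability $\mu(k)/\mb$ and a star from $P(\cdot|k)$. Port $i$ is the root half-edge. To every other port $j$, attach an independent branch conditioned to have root type $\bar x_j$. The root half-edge has depth $0$, the root half-edges of the attached branches have depth $1$, and so on. We call all these half-edges \emph{inward}.

The \emph{Markov tree} $\TT_P$ has a root star with law $P$, and such a branch attached to every port. For a half-edge $h$, let $B_h$ be the branch on the side of $h$, rooted at $h$. In expressions involving $h$ and $\hb$ on $\TT_P$, we bias the root by its degree and let $h$ be a uniform port. Then $x_h\sim\rho$, the branches $B_h$ and $B_\hb$ are independent given $x_h$, and the law is invariant under exchanging them. The definition of $\Sigma$ and Lemma~\ref{lem-split} therefore apply to labelings of $\TT_P$ whose construction does not refer to the root.

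By induction on $j$, the expected number of inward half-edges of type $a$ at depth $j$ in a branch is at most $\Delta^j\rho(a)$. This has two consequences for tame $T$.
\begin{itemize}
\item[(T1)] For $f\ge0$, the expected sum of $f(B_g)$ over inward half-edges $g$ of depth at most $T$ is at most a tame multiple of $\EE f(B_h)$.
\item[(T2)] The law of the depth-$T$ neighborhood of the root of $\TT_P$ is a Lipschitz function of $P$ in total variation, with a tame constant. So is $\cut(P)$.
\end{itemize}
For (T2), couple the two trees one star at a time. Neither statement needs a lower bound on $\rho$ or the condition $\EE\sigma=0$.

Let $x$ be a labeling compatible with $G$. Unfold the neighborhood of a vertex to depth $T$ along non-backtracking paths, recording ports and stars. Replace the result by an error symbol if some edge is used twice. The empirical law of these neighborhoods is the \emph{$T$-statistic} of $(G,x)$. We compare it in total variation with the corresponding law for $\TT_P$.

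The theorems will follow from three propositions. The first plants a block model at any large size.

\begin{prop}\label{prop-plant}
Every block model has $\cB^*(P)\ge0$. If $\min\rho\ge1/\Lambda$ and $n$ is large, then
\[
\psi_p(d)\ge\cut(P)-4\sqrt{\mb(\cB^*(P)+\gamma)}-\gamma .
\]
\end{prop}

The second bounds the probability that a random graph can be labeled to look like $\TT_P$.

\begin{prop}\label{prop-rare}
There are a large $T$ and a small $\kappa$, depending only on $\Lambda$, such that the following holds for large $n$ and every block model $P$ on $A$. The $Q$-probability that $G$ has a compatible labeling whose $T$-statistic is within $\kappa$ of that of $\TT_P$ is at most $e^{-n(\cB^*(P)-\gamma)}$.
\end{prop}

The third uses the second to extract a block model from a single size.

\begin{prop}\label{prop-extract}
Let $1/\Lambda\le\alpha\le\mb$, and put $\Lambda'=\exp^{(\lceil C(1+\mb)^2/\alpha^2\rceil)}(\Lambda)$ for a suitable absolute constant $C$. If $n\ge\Lambda'$, there is a block model $P$ with $\min\rho\ge1/\Lambda'$ such that
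\[
\cut(P)\ge\psi_p(d)-2\sqrt\alpha,\qquad\cB^*(P)\le5\sqrt{\alpha(1+\mb)}.
\]
\end{prop}

\section{Belief Propagation}

For $\pi\in\cP_\rho$, a \emph{$\pi$-message} for a half-edge of type $a$ is a sample from $\eta(a)\pi(d\eta)/\rho(a)$. If the type has law $\rho$, its posterior given the message $\eta$ is $\eta$. A \emph{$\pi$-signal} at a port of type $a$ consists of $J(a)$ and a $\pi$-message for type $\bar a$. Its density with respect to $\pi\otimes(p_J)$ is $\ell(a)$. Thus $\cT\pi$ is the law of the posterior of the type at one port, given $(k,i)$ and independent signals at the other ports.

For $t\in(0,1]$, define $\cT_t$ and $\cB_t$ by replacing each $\ell_i$ with $1$, independently with probability $1-t$, and replacing the coefficient $\mb/2$ in $\cB$ with $t\mb/2$. Let $H_{\rm v}$ be the entropy of a star given its degree and independent signals, each port receiving a signal with probability $t$. Let $H_{\rm e}$ be the entropy of a type with law $\rho$, given one message and one signal, drawn independently given the type.

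\begin{lem}\label{lem-bethe}
$H_{\rm v}-\frac{t\mb}2H_{\rm e}=H(x|k)-\frac{t\mb}2D(\rho)+\cB_t(\pi)$.
\end{lem}

\begin{proof}
Put $c=\sum_a\rho(a)\EE[\ell(a)\log\ell(a)]=D(\rho)-\EE H(\eta)$. Bayes' formula gives
\[
H_{\rm v}=H(x|k)-t\mb c+\EE[Z_{\rm v}\log Z_{\rm v}],\qquad H_{\rm e}=\EE H(\eta)-c+\EE[Z_{\rm e}\log Z_{\rm e}].\qedhere
\]
\end{proof}

We allow the inward half-edges of a branch to carry extra random variables, provided the recursive description remains valid. That is, given the root star, the decorated sub-branches are independent copies of the decorated branch, conditioned on their root types. Each inward half-edge $h$ carries a uniform variable $U_h$, independent of its star and sub-branches.

An \emph{observation} $Y$ is a function of the decorated branch, and $Y_h$ is its value on $B_h$. Write $Y\preceq Y'$ if $Y$ is a function of $Y'$. If the posterior of $x_h$ given $Y_h$ has law $\pi$, put $\cB(Y)=\cB(\pi)$. The observation $\cT Y$ consists of $(k,i)$, $U_h$, and the signs and values of $Y$ of the sub-branches at depth $1$. Its posterior has law $\cT\pi$.

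\begin{lem}\label{lem-mono}
Let $R$ be a finite-valued observation, and suppose $Y\preceq(\cT Y,R)$. Define $Y^0=Y$, $Y^{j+1}=(\cT Y^j,R)$ and $Y^\infty=(Y^j)_{j\ge0}$. Then
\[
\cB(Y)-\mb H(R)\le\cB(Y^\infty)\le\cB^*(P).
\]
\end{lem}

\begin{proof}
For an observation $X$, write $\cB(X)=\cB_{\rm v}(X)-\frac{\mb}2\cB_{\rm e}(X)$ for the two terms of the Bethe functional. Since $Z_{\rm v}$ and $Z_{\rm e}$ are likelihood ratios, both terms are relative entropies. The first is that of the signs and observations arriving at a vertex, given its degree. The second is that of $(X_h,X_\hb,J)$. In both reference laws all coordinates are independent, with the law of $X$ or the law $(p_J)$.

Let $X\preceq X'$, and put $\iota(W)=I(X'_\hb;W_h,J\,|\,X_\hb)$. This is increasing in $W$. Refining one coordinate at a time, the chain rule and data processing give
\begin{equation}\label{eq-chain}
\begin{gathered}
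\mb\,\iota(\cT X)\le\cB_{\rm v}(X')-\cB_{\rm v}(X)\le\mb\,\iota(\cT X'),\\
\cB_{\rm e}(X')-\cB_{\rm e}(X)=\iota(X)+\iota(X').
\end{gathered}
\end{equation}

By induction $Y^j\preceq Y^{j+1}$. Put $c_j=H(R_h\,|\,Y^j_\hb,(\cT Y^j)_h,J)$. Applying \eqref{eq-chain} to this pair gives
\begin{align*}
\cB(Y^{j+1})-\cB(Y^j)&\ge\mb\big(\iota(\cT Y^j)-\iota(Y^{j+1})\big)\\
&=-\mb\,I\big(Y^{j+1}_\hb;R_h\,\big|\,Y^j_\hb,(\cT Y^j)_h,J\big)\ge-\mb(c_j-c_{j+1}).
\end{align*}
Summing over $j$ and using martingale convergence proves the first inequality.

If $\cT X'\preceq X'$, then \eqref{eq-chain} with $X=\cT X'$ gives $\cB(\cT X')\ge\cB(X')$. Since $\cT Y^\infty\preceq Y^\infty$, the observations $\cT^jY^\infty$ decrease and their Bethe values increase. By backward martingale convergence, the laws of their posteriors converge. The limit is a fixed point of $\cT$, which proves the second inequality.
\end{proof}

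For measures on a simplex, let $\|\cdot\|$ be the norm dual to the functions that are bounded by $1$ and $1$-Lipschitz in $\ell^1$.

\begin{cor}\label{cor-approx}
There is a small $\eps$ such that $\cB(\pi)\le\cB^*(P)+\gamma$ for all $\pi\in\cP_\rho$ with $\|\pi-\cT\pi\|\le\eps$.
\end{cor}

\begin{proof}
Couple $\eta\sim\cT\pi$ and $\eta'\sim\pi$ so that $\EE|\eta-\eta'|_1\le\eps$. We convert a $\cT\pi$-message $\eta$ for a type $a$ into a $\pi$-message. Use $U_h$ to draw $\eta'$ given $\eta$. With probability $\min(1,\eta'(a)/\eta(a))$, output $\eta'$ and set $R_h=*$. The joint law of the type and an accepted output is dominated by $\eta'(a)\pi(d\eta')$. On rejection, set $R_h=a$ and use an independent part of $U_h$ to draw the output from the remaining mass for type $a$. The output is a $\pi$-message and a function of $(\eta,U_h,R_h)$. Moreover, $R_h\ne*$ with probability at most $\eps$.

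Place independent $\pi$-messages at depth $j$. Work towards the root, alternately applying Bayes' formula and this conversion. The resulting laws are consistent in $j$, so they define a decorated branch. Its root message $Y$ satisfies $Y\preceq(\cT Y,R)$ and $\cB(Y)=\cB(\pi)$. Now apply Lemma~\ref{lem-mono}.
\end{proof}

For an exact fixed point no conversion is needed, and the construction gives $Y\preceq\cT Y$.

\section{Proof of Proposition~\ref{prop-plant}}\label{sec-plant}

Take $1-t$ small and let $m=\lfloor tN/2\rfloor$. Give the vertices independent spins and stars with laws $P(\cdot|d(v))$. Draw independent types $a_1,\dots,a_m\sim\rho$. Choose distinct half-edges $h_i,h_i'$ of types $a_i,\bar a_i$ uniformly, and join them with sign $J(a_i)$. We condition on this being possible, which has probability $1-o(1)$.

Let $\cE$ be the list of these \emph{planted} signed edges; it does not record the types. The planted edges are exchangeable, and their orientations are uniform. Call the other half-edges \emph{free}. Complete $\cE$ to a configuration $G$ by matching the free half-edges uniformly, with independent signs of law $(p_J)$.

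The spins are within $o(n)$ changes of a bisection. Hence
\begin{equation}\label{eq-planted-cut}
\EE\,MB(G)\ge n\cut(P)-(1-t)N-o(n).
\end{equation}
There are $N\rho(a)+o(n)$ half-edges of type $a$, of which $tN\rho(a)+o(n)$ are planted. Let $\mathbf x$ be the collection of all stars. Comparing $\cE$ with a uniform list with independent signs, and using data processing and Stirling's formula, we obtain
\begin{equation}\label{eq-planted-kl}
\KL(G\|Q)\le mD(\rho)-nH(x|k)+H(\mathbf x|\cE)+o(n).
\end{equation}
We will bound the right side by $n(\cB^*(P)+\gamma)$.

\subsection{Pinning}

Choose $\theta$ uniformly in $\{0,\dots,\lfloor\sqrt n\rfloor\}$, and reveal the stars of $\theta$ independent uniform vertices. Let $\cD$ consist of $\cE$ and these pins, and let $\cD^-$ be $\cD$ without the last edge. Then $H(\mathbf x|\cE)\le H(\mathbf x|\cD)+o(n)$.

Let $b_\theta$ be the conditional entropy of the star at a uniform vertex, given $\cE$ and $\theta$ pins. For three independent uniform vertices, the expected relative entropy of the joint posterior from the product of its marginals is $(b_\theta-b_{\theta+1})+(b_\theta-b_{\theta+2})$. Its average over $\theta$ telescopes and is $o(1)$. By Pinsker's inequality, the three stars are independent given $\cD$, up to $o(1)$ in total variation. The same holds given $\cD^-$. It also holds for the vertices of uniform free half-edges, whose law has tame density.

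Write $\eta_v$ and $\eta_h$ for the posteriors of $x_v$ and $x_h$ given $\cD$.

\subsection{Replicas}

Draw $r$ independent samples from the posterior of $\mathbf x$ given $\cD$. Let $y_v$ record the $r$ stars at $v$, the set of planted ports, and the signs at $v$. The type of a planted half-edge is its $r$-tuple of sampled types. The type of a free half-edge is its sign in $G$. Lemma~\ref{lem-first} and the Gibbs inequality give
\[
rH(\mathbf x|\cD)\le H(y|G)\le\KL(G\|Q)+n\,\EE\Sigma(y)+o(n).
\]

Condition on $(\cD,G)$, and let $V$ be a uniform vertex. By concavity, the expected entropy of the empirical label law is at most
\[
H(y_V)=r\avg_vH(\eta_v)+I(V;y_V).
\]
The order of the $r$ samples says nothing about $V$. So $I(V;y_V)\le C_1\log(r+1)$, with $C_1$ tame and independent of $r$.

By pairwise independence and Chebyshev's inequality, the empirical law of the planted types is within $o(1)$ of $\avg_h\eta_h^{\otimes r}$, where the average is over planted half-edges. The entropy of the type law is therefore at least $tr\avg_hH(\eta_h)-o(1)$. Also $\KL(G\|Q)/n$ has a tame bound independent of $r$, by \eqref{eq-planted-kl}. Taking $r$ large gives
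\begin{equation}\label{eq-replica}
\frac1nH(\mathbf x|\cE)\le\EE\Big[\avg_vH(\eta_v)-\frac{t\mb}2\avg_hH(\eta_h)\Big]+\frac\gamma4+o(1).
\end{equation}

\subsection{The Cavity Equations}

A vertex has \emph{kind} $(k,S)$ if it has degree $k$ and set of planted ports $S$. Let $\nu_{k,S}=\frac1n\sum\delta_{\eta_v}$, summed over the vertices of this kind. Let $\pi$ be the empirical law of $\eta_h$ over free half-edges. A superscript $-$ denotes the same objects for $\cD^-$.

The free types have frequencies $\rho+o(1)$, so $\pi$ has mean $\rho+o(1)$. The formulas for $\cT_t$ and $\cB_t$ still make sense for such $\pi$. Since $\min\rho\ge1/\Lambda$, they are H\"older continuous with tame constants.

Given $(\mathbf x,\cD^-)$, the law of the last edge $(h,h',J)$ is within $o(1)$ of the measure with density
\[
\frac{\one\{x_{h'}=\bar x_h,\ J(x_h)=J\}}{\rho(x_h)p_J}
\]
with respect to two independent uniform free half-edges and a sign of law $(p_J)$. Apply the three-vertex independence to the endpoints of this edge and a further uniform vertex. Bayes' formula gives two conclusions, each up to $o(1)$.
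\begin{itemize}
\item The last edge does not change the posterior at the further vertex. So $\|\nu_{k,S}-\nu_{k,S}^-\|$ and $\|\pi-\pi^-\|$ are $o(1)$.
\item The posterior at the vertex of $h$ is updated by one $\pi^-$-signal at $h$.
\end{itemize}

Let $\mathcal U_i$ denote the update by a $\pi$-signal at port $i$:
\[
\int f\,d(\mathcal U_i\nu)=\int\EE\big[|w|_1f(w/|w|_1)\big]\,\nu(d\eta),\qquad w(x)=\eta(x)\ell(x_i).
\]
Fix $i\notin S$ and a test function $f$ for $\|\cdot\|$, and put
\[
X=\frac1t\int f\,d\nu_{k,S\cup\{i\}}-\frac1{1-t}\int f\,d(\mathcal U_i\nu_{k,S}).
\]
Let $\chi=\mb f(\eta_v)$ if $h_m$ is port $i$ of a vertex $v$ of kind $(k,S\cup\{i\})$, and let $\chi=0$ otherwise.

By exchangeability, the mean of $\chi$ given the pins and the unordered, unoriented planted edges is the first term of $X$, up to $o(1)$. By the second conclusion above, its mean given $\cD^-$ is the term subtracted in $X^-$, up to $o(1)$. Since $X-X^-=o(1)$, we get
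\[
\EE X^2=\EE[X\chi]-\EE[X^-\chi]+o(1)=o(1).
\]
Taking a finite net of test functions gives
\begin{equation}\label{eq-cavity}
\Big\|\nu_{k,S\cup\{i\}}-\frac t{1-t}\,\mathcal U_i\nu_{k,S}\Big\|=o(1).
\end{equation}

By symmetry, all unpinned vertices of kind $(k,\emptyset)$ have the same posterior. The number of them with star $x$ is $n\mu(k)(1-t)^kP(x|k)+o(n)$. Thus $\nu_{k,\emptyset}$ is within $o(1)$ of $\mu(k)(1-t)^k\delta_{P(\cdot|k)}$.

Move $\pi$ by $o(1)$ so that it lies in $\cP_\rho$. By \eqref{eq-cavity} and induction, $\nu_{k,S}$ is within $o(1)$ of $\mu(k)t^{|S|}(1-t)^{k-|S|}$ times the law of the posterior given $\pi$-signals at $S$. Taking marginals at free ports gives $\|\pi-\cT_t\pi\|=o(1)$. Taking marginals at planted ports shows that the bracket in \eqref{eq-replica} is $H_{\rm v}-\frac{t\mb}2H_{\rm e}+o(1)$. By Lemma~\ref{lem-bethe} and \eqref{eq-planted-kl},
\[
\tfrac1n\KL(G\|Q)\le\EE\,\cB_t(\pi)+\gamma/4+o(1).
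\]

Finally, $\cT_t$ and $\cB_t$ differ from $\cT$ and $\cB$ by at most $C_2(1-t)$, with $C_2$ tame and independent of $t$. For $1-t$ small and $n$ large, Corollary~\ref{cor-approx} with accuracy $\gamma/4$ gives $\KL(G\|Q)\le n(\cB^*(P)+\gamma)$. Since $\gamma$ is arbitrary, $\cB^*(P)\ge0$. The proposition now follows from \eqref{eq-transport} and \eqref{eq-planted-cut}.\qed

\section{Proof of Proposition~\ref{prop-rare}}\label{sec-rare}

We construct a local rule that turns $\TT_P$ into a labeling with $\Sigma\le-\cB^*(P)+\gamma$, and then apply Lemma~\ref{lem-first}. No lower bound on $\rho$ is used in this section. Put $\beta=\gamma/(12\Delta)$.

\subsection{Making the Messages Local}

Realize a maximizing fixed point by an observation $Y\preceq\cT Y$. At each vertex independently, let $R$ be the star of that vertex with probability $\eps$, and $*$ otherwise. Let $R_h$ be the value at the vertex of $h$. Choose $\eps_0$ small so that $H(R_h)\le\beta$ for $\eps\le\eps_0$.

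Form $Y^j$ and $Y^\infty$ as in Lemma~\ref{lem-mono}. Let $\eta_h$ be the posterior of $x_h$ given $Y^\infty_h$, and let $\pi$ be its law. Then
\begin{equation}\label{eq-boost}
\cB(\pi)\ge\cB^*(P)-\mb\beta .
\end{equation}
By Bayes' formula, $\eta_h$ is a function $\Phi_j$ of the messages $\eta_g$ at depth $j$ and the \emph{visible data} above them: the shape of the tree, the signs, and $R$.

Let $\cF_j$ be generated by the stars and visible data of the first $j$ generations of the branch. We claim that for some $\eps\le\eps_0$,
\begin{equation}\label{eq-local}
v_j:=\EE\big|\eta_h-\EE[\eta_h|\cF_j]\big|_2^2\le\frac1{\eps_0j}\qquad\text{for all }j\ge1.
\end{equation}
Let $\eta_h^g$ be the posterior given $(Y_h^\infty,x_g)$. Put $\Inf_j(\eps)=\EE\sum_g|\eta_h^g-\eta_h|_2^2$, summed over the inward half-edges of depth $j$.

The expected squared norm of the posterior given $Y^l$ is a polynomial in $\eps$, with values in $[0,1]$ for $\eps\in[0,1]$. By Russo's formula and orthogonality of martingale increments, its derivative is at least the sum over $j<l$ of the analogues of $\Inf_j$ for $Y^l$. Letting $l\to\infty$ and using Fatou's lemma gives $\int_0^1\sum_j\Inf_j(\eps)\,d\eps\le1$. Fix $\eps\le\eps_0$ with $\sum_j\Inf_j(\eps)\le1/\eps_0$.

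Given $\cF_j$, the decorated sub-branches at depth $j$ are independent, and $\eta_h^g$ does not depend on the one at $g$. The Efron--Stein inequality gives $v_j\le\Inf_j(\eps)$. Since $v_j$ is nonincreasing, \eqref{eq-local} follows.

In particular, $\eta_h$ is a function of the types and $R$ in $B_h$. We use this function to define $\eta_h$ for every half-edge of $\TT_P$. Let $\cA$ be generated by all messages and all visible data. It is the increasing limit, over finite subtrees, of the $\sigma$-algebras generated by the visible data in the subtree and the messages entering it. Hence, given $\cA$, the types on a finite subtree have the law given by Bayes' formula from these data. In particular, given $\cA$ and the type of an edge, the types on its two sides are independent.

Lemma~\ref{lem-bethe} with $t=1$ now gives
\begin{equation}\label{eq-cond-bethe}
H(x_1,\dots,x_k|\cA)-\frac{\mb}2H(x_h|\cA)\ge\Sigma(x)+\cB(\pi)-\mb\beta .
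\end{equation}
The last term accounts for the value of $R$ at the root.

\subsection{Rounding the Messages}

Let $\lfloor\eta\rfloor_L$ round each coordinate of $\eta$ down to a shifted grid of mesh $1/L$, replacing negative values by $0$. For a uniform shift, $\lfloor\eta\rfloor_L\ne\lfloor\hat\eta\rfloor_L$ with probability at most $L\,\EE|\eta-\hat\eta|_1$. For each grid we use this bound for at most two estimators $\hat\eta$, neither depending on the shift of that grid. So we can fix a shift for which it holds with $3L$ in place of $L$.

Put $q_h=\lfloor\eta_h\rfloor_L$. Let $x'$ be a conditionally independent copy of all the types, given $\cA$. Independently for each $h$, set $R'_h=*$ with probability $q_h(x'_h)/\eta_h(x'_h)$, and $R'_h=x'_h$ otherwise. Then $R'_h\ne*$ with probability at most $|A|/L$. Choose $L$ large so that $H(R'_h)\le\beta$, and put
\[
z_h=(R_h,q_h,R'_h).
\]
For any family of half-edge variables $u$, let $u_h^{[j]}$ record the shape and signs of $B_h$ to depth $j$, together with $u_g$ for all inward $g$ of depth at most $j$.

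Although $L$ is fixed, $z$ determines the messages to arbitrary accuracy:
\begin{equation}\label{eq-decode}
\EE\big|\eta_h-\EE[\eta_h|z_h^{[j]}]\big|_2^2\le4v_j .
\end{equation}
To see this, note that the event $\{x'_g=a,\ \eta_g\in d\eta,\ R'_g=*\}$ has mass $\lfloor\eta\rfloor_L(a)\,\pi(d\eta)$. When $R'_g\ne*$, the type is known. So $\eta_g$ and $x'_g$ are independent given $(q_g,R'_g)$. A fresh sample $\tilde\eta_g$ from the law of $\eta_g$ given $(q_g,R'_g)$ is therefore again a $\pi$-message for $x'_g$.

Draw these samples independently at depth $j$, and let $\cF_j'$ be the analogue of $\cF_j$ for $x'$. Given $\cF'_j$, the vector $\Phi_j(\tilde\eta)$ has the same law as $\eta_h$. Both are at $L^2$ distance $\sqrt{v_j}$ from $\EE[\eta_h|\cF'_j]$. Since $\Phi_j(\tilde\eta)$ depends only on $z_h^{[j]}$ and independent randomness, \eqref{eq-decode} follows.

\subsection{The Entropy of the Rounded Messages}

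By \eqref{eq-local} and Fano's inequality, we can choose $j_1$ large so that $H(q_h|\cF_{j_1})\le\beta$. For a large $j_2>j_1$ to be fixed below, define the labeling
\[
\xi_h=\big(J(x_h),z_h^{[j_2]},z_\hb^{[j_2]}\big).
\]
We claim that
\begin{equation}\label{eq-certificate}
\Sigma(\xi)\le-\cB^*(P)+\gamma/2 .
\end{equation}

Let $y$ have types $(\xi_h,X_{\rm e})$, where $X_{\rm e}=(x_h^{[j_1]},x_\hb^{[j_1]})$. Its root label consists of the root label of $\xi$ and a collection $X_{\rm v}$ of types of $x$. We can build $y$ from $x$ in four steps:
\begin{enumerate}
\item append $R$ and $R'$ to the vertex labels;
\item split repeatedly to transmit $(x,R)^{[j_1]}$;
\item append $q$ to the vertex labels;
\item split repeatedly to transmit $z^{[j_2]}$.
\end{enumerate}
The first step raises $\Sigma$ by at most $2\mb\beta$, and the third by at most $\mb\beta$. By Lemma~\ref{lem-split},
\begin{equation}\label{eq-y-upper}
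\Sigma(y)\le\Sigma(x)+3\mb\beta .
\end{equation}

Since $\xi$ is independent of $x$ given $\cA$, the entropy of $X_{\rm v}$ given the root label of $\xi$ is at least $H(X_{\rm v}|\cA)$. In the other direction, we can choose $j_2$ so that
\begin{equation}\label{eq-edge}
H(X_{\rm e}|\xi_h)\le H(X_{\rm e}|\cA)+\beta .
\end{equation}
Indeed, the law of $X_{\rm e}$ given $\cA$ depends only on the messages $\eta_g$ at depth $j_1$ in the two branches, and on the visible data above them. Given $X_{\rm e}$ and these visible data, the $\eta_g$ are independent $\pi$-messages. By the chain rule and (T1), replacing them by $\zeta_g=\lfloor\eta_g\rfloor_{L'}$ raises the conditional entropy of $X_{\rm e}$ by at most a tame multiple of
\[
I(x_h;\eta_h|\zeta_h)=\EE H(\EE[\eta_h|\zeta_h])-\EE H(\eta_h).
\]
The multiple does not depend on $L'$, so the increase is at most $\beta/2$ for large $L'$. Then \eqref{eq-decode}, (T1) and Fano's inequality give $H((\zeta_g)_g|\xi_h)\le\beta/2$ for large $j_2$. This proves \eqref{eq-edge}.

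Put $b=H(x_\hb^{[j_1]}|x_h,\cA)$. The Markov property given $\cA$ shows that
\[
H(X_{\rm v}|\cA)=H(x_1,\dots,x_k|\cA)+\mb b,\qquad H(X_{\rm e}|\cA)=H(x_h|\cA)+2b.
\]
With \eqref{eq-cond-bethe} and \eqref{eq-edge}, this gives
\[
\Sigma(y)-\Sigma(\xi)\ge\Sigma(x)+\cB(\pi)-2\mb\beta .
\]
Together with \eqref{eq-boost} and \eqref{eq-y-upper}, this proves \eqref{eq-certificate}.

\subsection{Transfer to Finite Graphs}

The law of $\xi$ is unchanged if $R'$ is generated from $x$ instead of $x'$. Do this, and replace each $\eta_h$ by $\hat\eta_h=\EE[\eta_h|\cF_{j_3}]$.

If the rounded value $q_h$ is unchanged, then the probability of $R'_h=*$ changes by at most $\min(1,|\eta_h-\hat\eta_h|_1/\eta_h(x_h))$. Also $\eta_h(x_h)<s$ with probability at most $|A|s$. By \eqref{eq-local} and (T1), a large $j_3$ makes the root label of $\xi$ change with any prescribed small probability.

We now have a rule of tame radius, using the types and independent coins, with a label set of tame size. Its output on $\TT_P$ has $\Sigma\le-\cB^*(P)+2\gamma/3$. Take $T$ larger than its radius. Apply the rule to a compatible pair $(G,x)$ along non-backtracking paths, with a default value of $z_h$ wherever it is undefined. The output is compatible with $G$.

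Suppose the $T$-statistic of $(G,x)$ is within a small $\kappa$ of that of $\TT_P$. Each coin affects a tame number of labels. By Chebyshev's inequality and continuity of $\Sigma$, some choice of coins gives a labeling with $\Sigma\le-\cB^*(P)+3\gamma/4$. Lemma~\ref{lem-first} completes the proof.\qed

\section{Proof of Proposition~\ref{prop-extract}}\label{sec-extract}

We first show that a labeling can either be refined to decrease $\Sigma$, or be made to look like a Markov tree by changing few edges.

\subsection{Refining}

Let $x$ be a labeling compatible with $G$, with empirical law $\hat P$. Let $T$ and $K$ be tame, and give every edge a \emph{mark} $\tau\in[K]$. Call $\tau$ \emph{typical} if the empirical law of the marked stars is within $n^{-1/4}$ of the law obtained from $\hat P$ by marking the ports independently and uniformly. If $G$ has at most $\sqrt n$ loops, then all but a fraction $o(1)$ of the markings are typical, by Chebyshev's inequality.

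Start from the types $(x_h,\tau_h)$, and perform the following round for $s=1,\dots,K$. For each $h$ of mark $s$, let its \emph{class} $c_h$ consist of its port number and the current label of its vertex. Split the edges of mark $s$ by $c$. Then split the edges of mark at most $s$ another $2T$ times, each time by the port number and the current vertex label. In each splitting, $\phi$ is constant on the remaining edges.

Call the final labeling $x^+$. Its label and type sets have tame size. Put
\[
\mathcal I=I(c_h;c_\hb\,|\,x_h,\tau_h).
\]
Adding typical marks raises $\Sigma$ by at most $\frac{\mb}2\log K+o(1)$. At the start of round $s$, a half-edge of mark $s$ still has type $(x_h,s)$. So Lemma~\ref{lem-split} gives
\begin{equation}\label{eq-refine}
\Sigma(x^+)\le\Sigma(x)+\frac{\mb}2\log K-\frac{\mb}2\mathcal I+o(1).
\end{equation}

\subsection{Rewiring}

Let $T_1$ be a tame bound on the number of edges in a depth-$T$ neighborhood.

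\begin{lem}\label{lem-rewire}
Suppose $\tau$ is typical, $\mathcal I\le(\alpha/\mb)^2$, and $n$ is large. There is a random configuration $G'$, compatible with $(x,\tau)$ and obtained from $G$ by rematching a set $F$ of at most $\alpha n$ half-edges, with the following properties.
\begin{enumerate}
\item Each outcome $(F,G')$ has probability at most $(N/|F|)^{|F|/2}e^{o(n)}/X(F)$, where $X(F)$ is the number of matchings of $F$ compatible with $(x,\tau)$.
\item With probability at least $\frac12$, the $T$-statistic of $(G',x)$ is within $T_1^2/K+o(1)$ of that of $\TT_{\hat P}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $n(a,s)$, $n(c)$ and $n(c,c')$ count the half-edges with $(x_h,\tau_h)=(a,s)$, with $c_h=c$, and with $(c_h,c_\hb)=(c,c')$, respectively. If $c$ and $c'$ have marked types $(a,s)$ and $(\bar a,s)$, put
\[
n^\circ(c,c')=n(c)n(c')/n(a,s),
\]
and otherwise put $n^\circ(c,c')=0$. Round these numbers down to even integers, and pair the leftover half-edges compatibly. This gives attainable counts $n^*(c,c')$ within a tame distance of $n^\circ(c,c')$.

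For each pair of classes with $n(c,c')>n^*(c,c')$, remove a uniform set of edges accounting for the excess. Let $F$ be the set of freed half-edges. Match $F$ uniformly, subject to making all counts equal to $n^*$. By Pinsker's inequality,
\[
|F|\le N\sqrt{\mathcal I/2}+o(n)\le\alpha n .
\]

Let $\nu$ be the empirical law of the class pairs on the new edges. By \eqref{eq-count}, the number of permitted matchings of $F$ is
\[
X(F)\exp\Big(-\frac{|F|}2I_\nu(c;c'|x,\tau)+o(n)\Big).
\]
Under $n^\circ/N$ the two classes are independent given the marked type. Since $\nu\le n^*/|F|$,
\[
|F|\,I_\nu(c;c'|x,\tau)\le|F|\KL(\nu\,\|\,n^\circ/N)\le|F|\log(N/|F|)+o(n).
\]
This proves (1).

For (2), define a \emph{pattern} to be a tree of diameter at most $2T$ whose vertices carry marked stars, and whose edges join specified compatible ports and have distinct marks. For a vertex $o$ of a pattern $\mathsf t$, let $f_{\mathsf t,o}(v)$ be the probability that following the ports of $\mathsf t$ in $G'$, starting with $o$ at $v$, reproduces $\mathsf t$.

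We claim that if $s$ exceeds all edge marks of $\mathsf t$, then $f_{\mathsf t,o}(v)$ is determined by the label of $v$ at the start of round $s$. Here $G$, $x$ and $\tau$ are fixed, and $\hb$ always denotes the partner in $G$.

Put $e_h=(c_h,c_\hb)$, and let $\omega(h,h')$ be the probability that $h$ and $h'$ are matched in $G'$. By symmetry, $\omega(h,\hb)$ depends only on $e_h$. For $h'\notin\{h,\hb\}$, the value $\omega(h,h')$ depends only on $(e_h,e_{h'})$. So for every function $f$ on half-edges there are functions $u_1,u_2,u_3$ with
\[
\sum_{h'}\omega(h,h')f(h')=u_1(e_h)+u_2(e_h)f(\hb)+u_3(e_h)f(h).
\]
Edges of different marks are rewired independently. So, when the star at $v$ is correct, $f_{\mathsf t,o}(v)$ is a product of such sums, one for each edge at $o$. By induction on the depth of $\mathsf t$, it is determined by the radius-$2T$ unfolding of $G$ at $v$ along edges of mark less than $s$, decorated with the marked stars and the $e_h$ of mark less than $s$. Round $s-1$ places these data in the label of $v$. This proves the claim.

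Let $W(\mathsf t)=\sum_vf_{\mathsf t,o}(v)$ be the expected number of copies of $\mathsf t$; it does not depend on $o$. Delete the edge of largest mark, of marked type $(a,s)$ say, to get patterns $\mathsf t_1$ and $\mathsf t_2$. By the claim, the probabilities of finding them behind given half-edges of mark $s$ are functions $g_1,g_2$ of the classes. By independence of the marks' rewirings,
\[
W(\mathsf t)=\sum_{c,c'}n^*(c,c')g_1(c)g_2(c')=\frac{W(\mathsf t_1)W(\mathsf t_2)}{n(a,s)}+o(n).
\]
Since $W(\mathsf t_i)\le n(a,s)$, the errors simply add when this is iterated. Hence $W(\mathsf t)/n$ is within $o(1)$ of the probability of $\mathsf t$ in the Markov tree of the empirical marked star law. By (T2), we may replace that tree by $\TT_{\hat P}$ with independent uniform edge marks.

The rewiring can be generated by independent uniform permutations of the edges in each class pair and of the freed positions in each class. A transposition changes boundedly many edges of $G'$. By Azuma's inequality, each pattern count is within $o(n)$ of its mean. Finally, the edge marks in the depth-$T$ neighborhood of the root of $\TT_{\hat P}$ are distinct with probability at least $1-T_1^2/K$, and distinct marks force distinct edges. This proves (2).
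\end{proof}

\subsection{Choosing the Bisections}

Let $\cN(G,u)$ count the bisections with $\cut_G(\sigma)\ge un$, and put $u_0=\psi_p(d)-n^{-1/4}$. By \eqref{eq-azuma} and Markov's inequality, with $Q$-probability at least $\frac12$ we have $\cN(G,u_0)\ge1$ and $G$ has at most $\sqrt n$ loops.

Since $\cN\le2^n$, each such $G$ has an integer $0\le i<\alpha^{-1/2}$ with
\[
\cN(G,u_0-(i+1)\alpha)\le e^{\sqrt\alpha\,n}\cN(G,u_0-i\alpha).
\]
By the pigeonhole principle, there are $u\ge u_0-\sqrt\alpha$, a number $S\ge1$, and a set $\cG$ of such configurations with $Q(\cG)\ge n^{-2}$, such that
\begin{equation}\label{eq-plateau}
\cN(G,u)\ge S,\qquad\cN(G,u-\alpha)\le2Se^{\sqrt\alpha\,n}\qquad(G\in\cG).
\end{equation}

Consider sets $\cS$ of triples $(G,\sigma,x)$ of the following form. The configuration $G$ lies in $\cG$, the bisection $\sigma$ has cut at least $un$, and $x$ is a compatible labeling whose types record the spins at both ends of each edge. Vertex labels now consist of the spin and the star, and all triples have the same empirical law $\hat P$ of labels. Call $\cS$ a \emph{family with parameters $(\Lambda,M)$} if $|A|\le\Lambda$ and:
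\begin{itemize}
\item[(a)] $\sum_{(G,\sigma,x)\in\cS}Q(G)\ge SMn^{-\Lambda}$;
\item[(b)] for every $\sigma$ and every configuration $G'$, at most $M$ of the labelings that occur with $\sigma$ in $\cS$ are compatible with $G'$.
\end{itemize}
Its \emph{potential} is $\Gamma=\Sigma(x)-\frac1n\log M$. By (a) and Lemma~\ref{lem-first}, $\Gamma\ge-o(1)$.

To start, let each type consist of the sign and the two spins, and keep the empirical law of largest total weight. After a tame increase of $\Lambda$, this is a family with $M=1$ and $\Gamma\le(1+2\mb)\log2$.

\subsection{The Iteration}

Given a family, take $T$ and $\kappa$ from Proposition~\ref{prop-rare} with $\gamma=\min(1,\sqrt\alpha)$, and let $K=\lceil4T_1^2/\kappa\rceil$. Refine every triple with every typical marking, and keep the refined empirical law of largest total weight. Call the result $\cS^+$.

Then $\cS^+$ is a family with $M^+=MK^{N/2}$ and with $\Lambda^+$ tame in $\Lambda$. Property (a) holds by counting empirical laws. For (b), suppose $x^+$ is compatible with $G'$. Then so is $(x,\tau)$. By induction over the splittings, $x^+$ is the refinement of $(x,\tau)$ computed in $G'$. So there are at most $MK^{N/2}$ possibilities.

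The value of $\mathcal I$ is the same for all triples of $\cS^+$. If $\mathcal I>(\alpha/\mb)^2$, replace $\cS$ by $\cS^+$. By \eqref{eq-refine}, the potential falls by at least $\alpha^2/(3\mb)$. This can happen only $O((1+\mb)^2/\alpha^2)$ times, and each step applies a bounded number of exponentials to $\Lambda$. For a suitable $C$, all parameters and all lower bounds on $n$ that arise are therefore at most $\Lambda'$.

We thus reach a family $\cS$ for which $\mathcal I\le(\alpha/\mb)^2$. Let $P=(1-\kappa')\hat P+\kappa'P_0$, where $\kappa'$ is small. Under $P_0$ the types are independent and uniform on $A$, and the spin is independent of them, with its mean chosen to make $\EE_P\sigma=0$. This is possible because the spin under $\hat P$ has mean at most $1/n$ in absolute value.

Then $P$ is a block model with $\min\rho\ge\kappa'/|A|$. Since types record spins, $\cut(\hat P)\ge u$. By (T2), we can choose $\kappa'$ so that $\cut(P)\ge\psi_p(d)-2\sqrt\alpha$, and so that the $T$-statistics of $\TT_P$ and $\TT_{\hat P}$ are within $\kappa/2$.

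It remains to bound $\cB^*(P)$. Give each triple of $\cS^+$ the mass $Q(G)$, and send this mass to quadruples $(G',\sigma,x,\tau)$ using Lemma~\ref{lem-rewire}. Let $\cG'$ be the event in Proposition~\ref{prop-rare} for $P$. By (a) and part (2) of the lemma, the quadruples with $G'\in\cG'$ receive mass at least $SM^+e^{-o(n)}$.

We now bound this mass from above. Rewiring preserves the number of edges of each sign, so $Q(G')=Q(G)$. Given a quadruple and $F$, there are at most $X(F)$ possible sources $G$. By part (1), a quadruple receives mass at most
\[
Q(G')e^{o(n)}\sum_{j\le\alpha n}\binom Nj\Big(\frac Nj\Big)^{j/2}\le Q(G')e^{2\alpha n\log(e\mb/\alpha)+o(n)}\le Q(G')e^{4\sqrt{\alpha\mb}\,n+o(n)}.
\]

Fix a configuration $G'$ that receives mass, and one of its sources $G\in\cG$. Any cut has values in $G$ and $G'$ that differ by at most $\alpha n$. Rewiring preserves the cut of the bisection recorded in the types. So by \eqref{eq-plateau}, the number of $\sigma$ occurring with $G'$ is at most
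\[
\cN(G',u)\le\cN(G,u-\alpha)\le2Se^{\sqrt\alpha\,n}.
\]
By (b), each of them occurs with at most $M^+$ pairs $(x,\tau)$. Comparing the two bounds gives
\[
Q(\cG')\ge\exp\big(-(\sqrt\alpha+4\sqrt{\alpha\mb})\,n-o(n)\big).
\]
Proposition~\ref{prop-rare} now yields $\cB^*(P)\le3\sqrt\alpha+4\sqrt{\alpha\mb}\le5\sqrt{\alpha(1+\mb)}$.\qed

\section{Proof of Theorems~\ref{thm-rate} and~\ref{thm-formula}}

\begin{proof}[Proof of Theorem~\ref{thm-rate}]
Let $\mu$ be rational and supported on $\{0,\dots,\Delta\}$, and let $\delta\in(0,\frac12)$. We claim that if $d$ and $d'$ both have empirical law $\mu$ and at least $\exp^{(\lceil C\delta^{-8}\rceil)}(\Delta)$ vertices, then
\begin{equation}\label{eq-cauchy}
|\psi_p(d)-\psi_p(d')|\le C(1+\mb)\delta .
\end{equation}
Since $|\psi_p|\le\mb/2$, we may assume $\mb\ge(1+\mb)\delta$. Coupling the signs gives $|\psi_p-\psi_{p'}|\le\mb|p-p'|$. So we may also assume $p\in\{0,1\}\cup[\delta,1-\delta]$.

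Apply Proposition~\ref{prop-extract} to $d$, with $\alpha=(1+\mb)\delta^4$ and $\Lambda=\Delta+\delta^{-4}$. It gives a block model with
\[
\cut(P)\ge\psi_p(d)-2(1+\mb)\delta^2,\qquad\cB^*(P)\le5(1+\mb)\delta^2 .
\]
Apply Proposition~\ref{prop-plant} to $P$ and $d'$, with $\gamma=\delta^2$ and with $\Lambda'$ in place of $\Lambda$. This gives $\psi_p(d')\ge\psi_p(d)-C(1+\mb)\delta$. Exchanging $d$ and $d'$ proves \eqref{eq-cauchy}.

Hence $\psi_p(d)$ has a limit $\Psi_p(\mu)$ as $n\to\infty$ with $\mu_d=\mu$. Any two rational laws are realized on a common, arbitrarily large number of vertices. By \eqref{eq-lip}, $\Psi_p$ is $2$-Lipschitz on rational laws, and so it extends to all laws with finite mean.

To prove \eqref{eq-rate}, we may assume that $\log^*n$ exceeds an absolute constant, since otherwise the bound is trivial for large $C$. Truncate the degrees at $\Delta=\log^*n$, and lower one degree by $1$ if needed to make the sum even. Call the result $\tilde d$. Then
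\[
\cW(\mu_d,\mu_{\tilde d})\le\sum_{k>\Delta}k\mu_d(k)+\frac1n .
\]
Take $\delta=C'(\log^*n)^{-1/8}$ for a sufficiently large absolute constant $C'$. Then $n\ge\exp^{(\lceil C\delta^{-8}\rceil)}(\Delta)$, so \eqref{eq-cauchy} gives
\[
|\psi_p(\tilde d)-\Psi_p(\mu_{\tilde d})|\le C(1+\mb_d)\delta .
\]
The Lipschitz bounds for $\psi_p$ and $\Psi_p$ now give \eqref{eq-rate}.

If $d_n$ converges in distribution to $\mu$, then the degrees are uniformly integrable. So the right side of \eqref{eq-rate} tends to $0$, and $\psi_p(d_n)\to\Psi_p(\mu)$. By Jensen's inequality, \eqref{eq-azuma} also holds for $HB_p$. The Borel--Cantelli lemma gives almost sure convergence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-comp}]
Choose $d$ with $\mu_d=\mu$, with even sum, and with $n$ so large that the right side of \eqref{eq-rate} is at most $\delta$. Compute the rational number $\psi_p(d)$ by enumerating configurations and bisections.
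\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-formula}]
Letting $n\to\infty$ and then $\gamma\to0$ in Proposition~\ref{prop-plant} gives
\[
\Psi_p(\mu)\ge\cut(P)-4\sqrt{\mb\,\cB^*(P)}
\]
for every block model $P$. Letting $\alpha\to0$ in Proposition~\ref{prop-extract} gives block models $P_j$ with $\cB^*(P_j)\to0$ and $\liminf_j\cut(P_j)\ge\Psi_p(\mu)$. These two facts imply both formulas.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AlBa}
D.~Aldous and A.~Bandyopadhyay.
A survey of max-type recursive distributional equations.
{\em Annals of Applied Probability}, 15:1047--1110, 2005.

\bibitem{ArLo}
P.~M. Aronow and P.~Lopatto.
Maximum cut and maximum bisection in random regular graphs.
arXiv:2609.19057, 2026.

\bibitem{BBS}
\'A.~Backhausz, C.~Bordenave, and B.~Szegedy.
Typicality and entropy of processes on infinite trees.
arXiv:2102.02653, 2021.

\bibitem{BaSz}
\'A.~Backhausz and B.~Szegedy.
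On large-girth regular graphs and random processes on trees.
{\em Random Structures \& Algorithms}, 53:389--416, 2018.

\bibitem{BGT}
M.~Bayati, D.~Gamarnik, and P.~Tetali.
Combinatorial approach to the interpolation method and scaling limits in sparse random graphs.
{\em Annals of Probability}, 41:4080--4115, 2013.

\bibitem{BoCa}
C.~Bordenave and P.~Caputo.
Large deviations of empirical neighborhood distribution in sparse random graphs.
{\em Probability Theory and Related Fields}, 163:149--222, 2015.

\bibitem{Bow}
L.~Bowen.
A measure-conjugacy invariant for free group actions.
{\em Annals of Mathematics}, 171:1387--1400, 2010.

\bibitem{CHI}
H.-B. Chen, F.-H. Ho, and V.~Issa.
Free energy of non-convex vector spin glasses.
arXiv:2610.18744, 2026.

\bibitem{CKPZ}
A.~Coja-Oghlan, F.~Krzakala, W.~Perkins, and L.~Zdeborov\'a.
Information-theoretic thresholds from the cavity method.
{\em Advances in Mathematics}, 333:694--795, 2018.

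\bibitem{DMS}
A.~Dembo, A.~Montanari, and S.~Sen.
Extremal cuts of sparse random graphs.
{\em Annals of Probability}, 45:1190--1217, 2017.

\bibitem{DoMo}
T.~Dominguez and J.-C. Mourrat.
Critical point representation of the mutual information in the sparse stochastic block model.
arXiv:2406.15233, 2024.

\bibitem{GuTo}
F.~Guerra and F.~Toninelli.
The thermodynamic limit in mean field spin glass models.
{\em Communications in Mathematical Physics}, 230:71--79, 2002.

\bibitem{Ho}
F.-H. Ho.
Convergence of the free energy of vector spin glasses with non-convex interactions.
arXiv:2609.39307, 2026.

\bibitem{Hua}
B.~Huang.
Convergence of maximum bisection ratio of sparse random graphs.
{\em Electronic Communications in Probability}, 23, 2018.

\bibitem{KrZd}
F.~Krzakala and L.~Zdeborov\'a.
Hiding quiet solutions in random constraint satisfaction problems.
{\em Physical Review Letters}, 102:238701, 2009.

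\bibitem{KYMP}
S.~Kumar, A.~Young, N.~Macris, and H.~Pfister.
Threshold saturation for spatially coupled LDPC and LDGM codes on BMS channels.
{\em IEEE Transactions on Information Theory}, 60:7389--7415, 2014.

\bibitem{Mon}
A.~Montanari.
Estimating random variables from random sparse observations.
{\em European Transactions on Telecommunications}, 19:385--403, 2008.

\bibitem{OAI}
OpenAI.
The M\'ezard--Parisi formula for diluted spin glasses.
Preprint, github.com/openai/math, 2026.

\bibitem{Pan}
D.~Panchenko.
The M\'ezard--Parisi formula.
arXiv:2610.39545, 2026.

\bibitem{Sal}
J.~Salez.
The interpolation method for random graphs with prescribed degrees.
{\em Combinatorics, Probability and Computing}, 25:436--447, 2016.

\end{thebibliography}
\end{document}
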